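\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\fre{\mathfrak{e}}

\begin{document}

\title[On path-by-path uniqueness]{On path-by-path uniqueness for It\^o's equations with Borel diffusion and drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Path-by-path uniqueness, strong solutions, discontinuous diffusion, singular drift}
\subjclass{60H10, 60H50, 60J60}

\begin{abstract}
We consider uniformly nondegenerate It\^o equations with Borel coefficients $\sigma$ and $b$. The energy of a solution is the integral along it of $|b|^{2}+G^{2}$, where $G$ is dominated by the maximal function of $D\sigma$. We prove that, for almost every Wiener trajectory, any two solutions of finite energy, adapted or not, either coincide or never meet. This holds for all starting points at once, with no further assumption on the coefficients. The power $2$ cannot be lowered.
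\end{abstract}

\maketitle

\section{Introduction}

This paper grew out of the questions on strong solutions and their uniqueness discussed by N.V. Krylov in \cite{Kr_23}. There the coefficients are small in Morrey classes, and one compares adapted solutions whose distributions admit certain estimates. We show that, for uniqueness, all of this can be replaced by one condition on individual trajectories, which may even depend on the future of the Wiener process.

Let $d_{1}\geq d\geq1$, $\delta\in(0,1]$, and let $\bS_{\delta}$ consist of the symmetric $d\times d$ matrices with spectrum in $[\delta,\delta^{-1}]$. On $[0,1]\times\bR^{d}$ take Borel functions $b$ and $\sigma$, with values in $\bR^{d}$ and in the $d\times d_{1}$ matrices, such that $a:=\sigma\sigma^{*}\in\bS_{\delta}$. Our object is the equation
\begin{equation}\label{eq}
x_{t}=x_{s}+\int_{s}^{t}\sigma(u,x_{u})\,dw_{u}+\int_{s}^{t}b(u,x_{u})\,du ,
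\end{equation}
where $w_{t}$ is a $d_{1}$-dimensional Wiener process.

The theory of strong solutions with irregular drift began with A. Zvonkin \cite{Zv_74} and A. Veretennikov \cite{Ve_80}. For constant $\sigma$, N.V. Krylov and M. R\"ockner \cite{KR_05} treated subcritical drifts, and M. R\"ockner and G. Zhao \cite{RZ_21} treated critical ones. The conjecture of \cite{Kr_23} on strong solvability with $D\sigma$ and $b$ small in Morrey classes is proved in \cite{Kr_22}. Recently S.E. Boutiah and D. Kinzebulatov \cite{BK_26} allowed form-bounded $D\sigma$, and D. Luo and G. Zhao \cite{LZ_26} constructed a flow of homeomorphisms when $D\sigma$ and $b$ have small form bounds. The uniqueness statements in these works concern adapted solutions.

One may ask for much more: fix a typical trajectory $w$ and look at all functions satisfying \eqref{eq}. This question is due to Krylov and was answered by A. Davie \cite{Da_07} for constant $\sigma$ and bounded $b$; see also \cite{Sh_16}. Still for constant $\sigma$, such path-by-path uniqueness is obtained in \cite{BFGM_19} for critical drifts and almost all starting points, and in \cite{ALL_23} under the condition of \cite{KR_05}. It does not follow from pathwise uniqueness (\cite{SW_20}). For variable $\sigma$ the equation has been understood in the sense of rough paths (\cite{Da_11}, \cite{DG_22}). The closest result we know is that of Z. Hao and K. L\^e \cite{HL_26}, who in this formulation reach the integrability of $b$ required in \cite{KR_05}. The rough path formulation involves the derivative of $\sigma$, so it does not apply to the discontinuous coefficients of \cite{Kr_23}.

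We impose no regularity on $\sigma$ or $b$ and define the stochastic integral by Riemann sums. The only condition is that
\begin{equation}\label{energy}
\cE(x):=\int_{s}^{T}\big(|b|^{2}+G^{2}\big)(t,x_{t})\,dt<\infty
\end{equation}
for the two solutions being compared, where
$$
G(t,x)=\sup_{\rho>0}\frac{1}{\rho|B_{\rho}|}\int_{B_{\rho}(x)}|\sigma(t,y)-\sigma(t,x)|\,dy .
$$
We call $\cE(x)$ the energy of $x$. For Sobolev $\sigma(t,\cdot)$, Poincar\'e's inequality bounds $G$ almost everywhere by a constant times the maximal function of $|D\sigma|$.

Theorem \ref{main} says that, outside one null set of trajectories $w$, two solutions of finite energy never branch and never merge. It also gives a modulus of continuity of the kind one has for log-Lipschitz vector fields, with the energy in the role of time. Consequently, existence of any solutions of finite energy, even anticipating ones, implies strong solvability (Theorem \ref{strong}). This applies, for almost all starting points, to the Morrey coefficients of \cite{Kr_23} and to incompressible equations with $D\sigma,b\in L_{2}$ of any size.

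Two limitations should be stated. Nothing is claimed about solutions of infinite energy, so we do not recover the unconditional statements of \cite{ALL_23} and \cite{HL_26}. Also, for $|b|=\gamma/|x|$ the energy of a solution issued from the origin is infinite, and at such starting points \cite{Kr_22} and \cite{LZ_26} give adapted solutions which our theorem does not cover. Some restriction is unavoidable (Remark \ref{sharp}).

In the proof we follow an anticipating solution by a solution of a smoothed equation, which we restart whenever it falls behind. The list of restarts measures how much the solution knows about the future. An entropy inequality bounds a Fisher information by the length of this list. In turn, the number of restarts is bounded by the square root of the product of the energy and the Fisher information. If the energy is small, the two bounds leave no room for restarts.

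Several ingredients are borrowed. Pathwise integration by Riemann sums goes back to \cite{Fo_81}, and maximal functions along solutions are used in \cite{CJ_18}. Smoothing a drift with weights given by the distribution of the solution is familiar from superposition principles (\cite{Fi_08}, \cite{Tr_16}). For entropy estimates of Fisher information see \cite{BKRS_15}, and for chaining with information bounds see \cite{AAV_18}.

Section \ref{setting} contains the statements and reduces the main one to an estimate on a single scale. That estimate is proved in Sections \ref{approx} and \ref{fisher}. Section \ref{applications} deals with strong solutions and examples.

As for notation, $B_{\rho}(x)$ is the open ball of radius $\rho$ centered at $x$, $B_{\rho}=B_{\rho}(0)$, and $D$ is the gradient in the space variables. For a function $\zeta$ on $\bR^{d}$ we write $\zeta_{\rho}(x)=\rho^{-d}\zeta(x/\rho)$. Convolutions act on $x$ only. Constants named $N$ vary from line to line and are determined by $d,d_{1},\delta$ and the mollifier fixed below.

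\section{Setting and main results}\label{setting}

Let $(\Omega,P)$ be the Wiener space of continuous $\bR^{d_{1}}$-valued functions $w$ on $[0,1]$. Fix a nonnegative $\zeta\in C^{\infty}_{0}(B_{1})$ with unit integral and set
$$
\rho_{j}=2^{-j},\quad\tau_{j}=8^{-j},\quad\kappa_{j}(t)=\tau_{j}\lfloor t/\tau_{j}\rfloor,\quad\sigma_{j}=\sigma*\zeta_{\rho_{j}}.
$$
We call $\tau_{j}\bZ$ the $j$th grid. If $K\geq1$ and $|y-x|\leq K\rho_{j}$, then $B_{\rho_{j}}(y)\subset B_{2K\rho_{j}}(x)$, so that
\begin{equation}\label{osc}
|\sigma_{j}(t,y)-\sigma(t,x)|+\rho_{j}|D\sigma_{j}(t,y)|\leq NK^{d+1}\rho_{j}G(t,x).
\end{equation}
The same is true with $a$ in place of $\sigma$.

By Kolmogorov's criterion the Wiener integrals
$$
\Sigma^{j}_{t}(y)=\int_{0}^{t}\sigma_{j}(u,y)\,dw_{u}
$$
have versions that are Borel in $w$ and continuous in $(t,y)$. We fix such versions. For a continuous $x$ on $[s,T]$ and $t\in[s,T]$ introduce the Riemann sums
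$$
I^{n}_{s,t}(x)=\sum_{i}\big(\Sigma^{n}_{t_{i+1}}(x_{t_{i}})-\Sigma^{n}_{t_{i}}(x_{t_{i}})\big),
$$
where $s=t_{0}<t_{1}<\dots$ is the partition of $[s,t]$ by the points of the $n$th grid.

\begin{definition}\label{path}
Given $w\in\Omega$, a function $x$ on $[s,T]\subset[0,1]$ is a \emph{path solution} of \eqref{eq} if it is H\"older continuous of every order less than $1/2$, $b(t,x_{t})$ is summable, and there are $\gamma,K>0$ such that for all $n\geq1$ and $t\in[s,T]$
\begin{equation}\label{rate}
\Big|x_{t}-x_{s}-I^{n}_{s,t}(x)-\int_{s}^{t}b(u,x_{u})\,du\Big|\leq K2^{-\gamma n}.
\end{equation}
\end{definition}

No measurability with respect to $w$ is required. If $\sigma$ is constant, \eqref{rate} is just \eqref{eq}, and we are in the setting of \cite{Da_07}. The restriction of a path solution to an interval with dyadic rational ends is a path solution. The next lemma shows that the usual solutions are included.

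\begin{lemma}\label{adapted}
Let $w$ be a Wiener process relative to a filtration. Let $x$ be an adapted process whose trajectories are H\"older continuous of order $2/5$ and make $G(t,x_{t})$ summable. Then (a.s.)
$$
\sup_{n}2^{n/4}\sup_{t}\Big|I^{n}_{s,t}(x)-\int_{s}^{t}\sigma(u,x_{u})\,dw_{u}\Big|<\infty .
$$
In particular, an It\^o solution of finite energy is (a.s.) a path solution.
\end{lemma}

Proof. After stopping we may assume that the H\"older constant of order $1/3$ and $\int G(t,x_{t})\,dt$ are bounded by a constant. The sum $I^{n}$ is the It\^o integral of $\sigma_{n}(u,x_{\kappa_{n}(u)\vee s})$. By \eqref{osc} and the boundedness of $\sigma$, the squared distance from this integrand to $\sigma(u,x_{u})$ is at most a constant times $\rho_{n}G(u,x_{u})$. By Doob's inequality the second moment of the supremum over $t$ is $O(2^{-n})$, which gives the assertion. \qed

\begin{theorem}\label{main}
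There is a set of full measure in $\Omega$ such that, for any $w$ in this set, any $[s,T]\subset[0,1]$, and any path solutions $x',x''$ on $[s,T]$ of finite energy, either $x'\equiv x''$ or $x'_{t}\ne x''_{t}$ for all $t$. Moreover,
\begin{equation}\label{modulus}
r_{0}\wedge\max_{[s,T]}|x''_{t}-x'_{t}|\leq\min_{[s,T]}|x''_{t}-x'_{t}|^{\vartheta},\quad
\vartheta=\tfrac12e^{-N\cE(x')-N\cE(x'')},
\end{equation}
where, for given $\sigma$ and $b$, the number $r_{0}>0$ depends only on $w$ and on a bound for the $C^{2/5}$-norms of $x'$ and $x''$.
\end{theorem}

\begin{theorem}\label{strong}
Take $x_{0}\in\bR^{d}$ and consider \eqref{eq} on $[0,1]$ with starting point $x_{0}$. The following are equivalent:

(a) on some probability space there is an It\^o solution whose energy is finite (a.s.);

(b) for almost every $w$ there is a path solution of finite energy;

(c) there is a strong solution whose energy is finite (a.s.).

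If they hold, the solutions in (a), (b), and (c) are (a.s.) the same function of $w$.
\end{theorem}

\begin{remark}\label{sharp}
Neither power $2$ in \eqref{energy} can be replaced by $q<2$. In \cite{LZ_26} there is an equation with unit $\sigma$ and $|b|\leq Kt^{-1/2}$ which, starting from zero, has a weak solution and no strong one. By the Yamada--Watanabe theorem, pathwise uniqueness fails for it.

For $G$, use the example of Zvonkin and Krylov recalled in \cite{Kr_23}. Let $d=d_{1}=2$, $b=0$, and let $\sigma(x)$ be the rotation by the argument of $x$. Then $G\leq N/|x|$. A solution $x_{t}$ issued from zero is a Wiener process, so $G^{q}(x_{t})$ is summable, and $-x_{t}$ is another solution. Both are path solutions by Lemma \ref{adapted}.
\end{remark}

We now state the estimate behind Theorem \ref{main}. Let $\Omega_{k}$ be the set of $w$ such that
\begin{equation}\label{good}
|\Sigma^{j}_{t}(y)-\Sigma^{j}_{u}(y)|\leq\rho_{j}/2
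\end{equation}
whenever $j\geq k$, $u\in\tau_{j}\bZ$, $u\leq t\leq u+\tau_{j}$, and $|y|\leq2^{j+1}$.

Take $p>d+1$ and apply the Burkholder--Davis--Gundy inequality and the Sobolev embedding on balls of radius $\rho_{j}$. For fixed $j,u$, the $p$th moment of the supremum of the left-hand side of \eqref{good} is at most a constant times $4^{jd}\tau_{j}^{p/2}$. Thus \eqref{good} fails for a given $j$ with probability $O(8^{j}4^{jd}2^{-jp/2})$. Taking $p$ large we see that almost every $w$ is in $\Omega_{k}$ for all large $k$.

For $\varepsilon_{0}\in(0,1]$ let $A_{k}$ be the set of $w\in\Omega_{k}$ for which there are points $s<T$ of the $k$th grid and path solutions $x',x''$ on $[s,T]$ with the following properties. Each of $x=x',x''$ satisfies
\begin{equation}\label{size}
|x_{t}|\leq2^{k},\qquad|x_{t}-x_{u}|\leq\rho_{j}/2\quad\text{if}\quad|t-u|\leq\tau_{j},\ j\geq k,
\end{equation}
and $\cE(x)\leq\varepsilon_{0}/k$, and
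\begin{equation}\label{apart}
15\rho_{k}\leq|x''_{s}-x'_{s}|\leq33\rho_{k},\qquad|(x''_{T}-x'_{T})-(x''_{s}-x'_{s})|\geq3\rho_{k}.
\end{equation}
These conditions are Borel in $(w,s,T,x',x'')$. Hence $A_{k}$ is analytic, and so it is $P$-measurable.

\begin{theorem}\label{key}
There is $\varepsilon_{0}=1/N$ such that $P(A_{k})\leq2^{-k}$ for all $k\geq3$.
\end{theorem}

{\bf Proof of Theorem \ref{main}}. By the Borel--Cantelli lemma almost every $w$ is in $\Omega_{k}\setminus A_{k}$ for all large $k$. Fix such a $w$ and put $\Delta_{t}=|x''_{t}-x'_{t}|$. Since $\tau_{j}^{2/5}=\rho_{j}^{6/5}$, there is $k_{0}\geq6$, depending on $w$ and the $C^{2/5}$-norms, such that for $k\geq k_{0}$ we have \eqref{size} and $w\in\Omega_{k}\setminus A_{k}$. Set $r_{0}=\rho_{k_{0}}$.

Suppose that $k\geq k_{0}$ and on some interval $\Delta$ passes from $16\rho_{k}$ to $32\rho_{k}$, or back. Move the ends of the interval inward to the $k$th grid. By \eqref{size} this changes $\Delta$ by at most $\rho_{k}$ at each end, so \eqref{apart} holds on the smaller interval. Therefore the total energy of $x'$ and $x''$ on it exceeds $\varepsilon_{0}/k$.

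Let $\Delta_{-}=\min\Delta$ and $\Delta_{+}=r_{0}\wedge\max\Delta$. We may assume that $\Delta_{-}<\Delta_{+}$. For the $k$ with $\Delta_{-}\leq16\rho_{k}$ and $32\rho_{k}\leq\Delta_{+}$, such passages occur on nonoverlapping intervals. Summing $1/k$ over these $k$ we get
$$
\cE(x')+\cE(x'')\geq\varepsilon_{0}\ln\frac{\ln(16/\Delta_{-})}{\ln(64/\Delta_{+})}\geq\varepsilon_{0}\ln\frac{\ln(1/\Delta_{-})}{2\ln(1/\Delta_{+})}.
$$
Thus $\Delta_{-}>0$ and \eqref{modulus} holds. The first assertion follows from \eqref{modulus}. \qed

\section{Approximation by adapted processes}\label{approx}

In this section and the next one we fix $k\geq3$ and $\varepsilon_{0}\in(0,1]$, put $\varepsilon=\varepsilon_{0}/k$, and assume that $P(A_{k})>2^{-k}$. We will get a contradiction if $\varepsilon_{0}$ is small. Constants $N$ are independent of $k$ and $\varepsilon_{0}$. Constants named $C$ may depend on everything except the indices $j,l,m,n$.

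Split $\bR^{d}$ into equal half-open cubes centered at the points of the lattice $\rho_{j}(100\sqrt d)^{-1}\bZ^{d}$. Let $[x]_{j}$ be the center of the cube containing $x$, so that $|[x]_{j}-x|\leq\rho_{j}/200$.

By the Jankov--von Neumann theorem (Theorem 18.1 of \cite{Ke_95}) we can choose $s,T,x',x''$ as measurable functions of $w\in A_{k}$. The quadruple $(s,T,[x'_{s}]_{k},[x''_{s}]_{k})$ takes at most $2^{Nk}$ values. Hence there is a Borel set $A\subset A_{k}$ with
\begin{equation}\label{PA}
P(A)\geq2^{-Nk}
\end{equation}
on which $s$, $T$, $g':=[x'_{s}]_{k}$, and $g'':=[x''_{s}]_{k}$ are constant. Losing at most half of $P(A)$, we may also assume two more things. First, \eqref{rate} holds on $A$ with constant $K$ and $\gamma\leq1$. Second, the H\"older constants of $x',x''$ of order $\alpha$ are bounded on $A$, where $\alpha<1/2$ is defined by $1/(2\alpha)=1+\gamma/12$.

Choose $w$ according to $P(\cdot\,|A)$, toss an independent fair coin, and let $x$ be $x'$ or $x''$ according to the outcome. From now on $E$ refers to this experiment, and time integrals without limits are over $[s,T]$. We write
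$$
G_{t}=G(t,x_{t}),\quad\fre_{t}^{2}=E\big(|b(t,x_{t})|^{2}+G_{t}^{2}\big),\quad\|H\|^{2}=E\int|H_{t}|^{2}\,dt .
$$
Note that $\int\fre_{t}^{2}\,dt\leq\varepsilon\leq1$.

Let $M\geq k$. We say that a process $H$ has \emph{complexity} $M$ if $H=H^{\xi}(w)$, where

(i) $\xi$ is a random variable with countably many values, and $E\ln(1/\nu(\xi))\leq M$ for some weights $\nu>0$ with $\sum\nu\leq1$;

(ii) for each fixed value of $\xi$, the process $H^{\xi}$ on $\Omega$ is progressively measurable.

\noindent When the $H^{\xi}$ are bounded, we define $\int H\,dw$ by substituting $\xi$ into the It\^o integrals of the $H^{\xi}$. The complexity of a function of several processes is at most the sum of their complexities.

\begin{lemma}\label{gibbs}
If $H$ has complexity $M$, then $E|\int H\,dw|\leq N\sqrt M\,\|H\|$.
\end{lemma}

Proof. We may suppose that the integral is real-valued. Including its sign in $\xi$, which adds $\ln2$ to $M$, we may drop the absolute value. For $\lambda>0$ let $Y^{\xi}=\lambda\int H^{\xi}dw-(\lambda^{2}/2)\int|H^{\xi}|^{2}dt$. For each fixed $\xi$ the $P$-integral of $\exp Y^{\xi}$ is at most one. Therefore $E\nu(\xi)\exp Y^{\xi}\leq1/P(A)$. By Jensen's inequality and \eqref{PA},
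$$
\lambda E\int H\,dw\leq(\lambda^{2}/2)\|H\|^{2}+NM,
$$
and it remains to choose $\lambda$. \qed

Let $\eta$ be the probability density proportional to $\exp(-\sqrt{1+|x|^{2}})$. Each derivative of $\eta$ is bounded by a constant times $\eta$, and $\eta(x+v)\leq e^{|v|}\eta(x)$. For $j\geq k$ introduce the nonrandom functions
$$
b_{j}=bI_{|b|\leq1/\rho_{j}},\quad
\bar b_{j}(t,x)=\frac{Eb_{j}(t,x_{t})\eta_{\rho_{j}}(x-x_{t})}{E\eta_{\rho_{j}}(x-x_{t})},\quad
\beta_{j}=\bar b_{j}*\eta_{\rho_{j}}.
$$
If $V$ is an independent variable with density $\eta_{\rho_{j}}$, then $\bar b_{j}(t,x_{t}+V)$ is the conditional expectation of $b_{j}(t,x_{t})$ given $x_{t}+V$. The function $\beta_{j}$ is Lipschitz in $x$ and bounded by $1/\rho_{j}$.

Put $o^{j}=0$, with one exception: $o^{k}=g'-g''$ on the event that $x''$ was chosen. We construct $y^{j}$ as follows. Let $y^{j}_{s}=[x_{s}+o^{j}]_{j}$; in particular, $y^{k}_{s}=g'$ for both outcomes of the coin. Between neighboring points $t'<t''$ of the $j$th grid solve the ordinary integral equation
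$$
y^{j}_{t}=y^{j}_{t'}+\Sigma^{j}_{t}(y^{j}_{t'})-\Sigma^{j}_{t'}(y^{j}_{t'})+\int_{t'}^{t}\beta_{j}(u,y^{j}_{u})\,du .
$$
If $|y^{j}_{t''-}-x_{t''}-o^{j}|\leq\rho_{j}$, put $y^{j}_{t''}=y^{j}_{t''-}$. Otherwise make a \emph{restart}, that is, put $y^{j}_{t''}=[x_{t''}+o^{j}]_{j}$. Let $R_{j}\leq8^{j}$ be the number of restarts and $\bar R_{j}=ER_{j}$. Also set
$$
\hat\sigma^{j}_{t}=\sigma_{j}(t,y^{j}_{\kappa_{j}(t)}).
$$
By \eqref{good}, \eqref{size}, \eqref{apart}, and \eqref{osc},
\begin{equation}\label{close}
|y^{j}_{t}-x_{t}-o^{j}|\leq3\rho_{j},\quad|y^{j}_{t}-x_{t}|\leq40\rho_{j},\quad|\hat\sigma^{j}_{t}-\sigma(t,x_{t})|\leq N\rho_{j}G_{t}.
\end{equation}
It follows from the properties of $\eta$ that $|\beta_{j}(t,y^{j}_{t})|\leq N(|\bar b_{j}|*\eta_{\rho_{j}})(t,x_{t})$. Hence
\begin{equation}\label{beta}
E|\beta_{j}(t,y^{j}_{t})|^{2}\leq N\fre_{t}^{2}.
\end{equation}

Let $\xi_{j}$ be the list of the pairs $(t,y^{j}_{t})$ for $t=s$ and for the times of restarts. For a fixed list, $y^{j}$ is an adapted semimartingale on $\Omega$ with martingale part $\int\hat\sigma^{j}dw$. Each pair has at most $2^{Nj}$ possible values, so we can use the weights $2^{-(Nj+1)(1+R_{j})}$. Thus $y^{j}$ and $\hat\sigma^{j}$ have complexity
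\begin{equation}\label{Mj}
M_{j}:=Nj(1+\bar R_{j})\geq j .
\end{equation}

We first need a rough bound for $\bar R_{j}$. Define $L^{j}$ by
$$
y^{j}_{t}=y^{j}_{s}+\int_{s}^{t}\hat\sigma^{j}_{u}\,dw_{u}+\int_{s}^{t}b(u,x_{u})\,du+L^{j}_{t}.
$$

\begin{lemma}\label{rough}
We have $\bar R_{j}\leq C2^{j}$ and $E\operatorname{Var}L^{j}\leq C$. Furthermore, $E|L^{j}_{t}|\to0$ as $j\to\infty$ for each dyadic rational $t$.
\end{lemma}

Proof. Take $n\geq j$ and put $J_{t}=I^{n}_{s,t}(x)-\int_{s}^{t}\hat\sigma^{j}_{u}\,dw_{u}$. Let $\theta$ be an $\bR^{d}$-valued process of complexity $NM_{j}$ with $|\theta|\leq1$. For $l>j$ let $\tilde x^{l}$ be processes of complexity $\tilde M_{l}$ such that $|\tilde x^{l}_{t}-x_{\kappa_{n}(t)}|\leq4\rho_{l}$. Assume that $\theta$ and the $\tilde x^{l}$ are constant between the points of the $n$th grid. We claim that
\begin{equation}\label{chain}
E\Big|\int\theta\cdot dJ\Big|\leq N\rho_{j}\sqrt{M_{j}}+N\sum_{l>j}\rho_{l}\tilde M_{l}^{1/2}.
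\end{equation}
Indeed, set $H^{j}=\hat\sigma^{j}$ and $H^{l}_{t}=\sigma_{l\wedge n}(t,\tilde x^{l}_{t})$ for $l>j$. By \eqref{osc} and \eqref{size},
$$
|H^{l}_{t}-\sigma_{n}(t,x_{\kappa_{n}(t)})|\leq N\rho_{l}G_{t},\quad l\geq j .
$$
Here for $l\leq n$ we compare both terms with $\sigma(t,x_{t})$, and for $l>n$ we use the bound for $D\sigma_{n}$. Since $\Sigma^{n}$ is continuous in $y$, the integrals $\int\theta\cdot H^{l}dw$ tend to $\int\theta\cdot dI^{n}$ as $l\to\infty$. Applying Lemma \ref{gibbs} to $\theta\cdot(H^{l+1}-H^{l})$ and summing we get \eqref{chain}.

From one restart (or from $s$) to just before the next one, $y^{j}-x$ moves by at least $\rho_{j}/2$. On this interval let $\theta$ be a basis vector or its opposite, chosen so that its scalar product with the displacement is at least $\rho_{j}/(2\sqrt d)$. After the last restart let $\theta=0$. Then $\theta$ has complexity $NM_{j}$, and by \eqref{rate}
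$$
\frac{\rho_{j}R_{j}}{2\sqrt d}\leq\int\big(|\beta_{j}(t,y^{j}_{t})|+|b(t,x_{t})|\big)\,dt+\Big|\int\theta\cdot dJ\Big|+2K2^{-\gamma n}R_{j}.
$$
Take the least $n\geq j$ with $K2^{-\gamma n}\leq\rho_{j}/(8\sqrt d)$, so that $n\leq j/\gamma+C$. We use \eqref{beta} and \eqref{chain} and absorb $N\rho_{j}\sqrt{M_{j}}$ by Young's inequality. This gives
\begin{equation}\label{boot}
\rho_{j}\bar R_{j}\leq N+N\sum_{l>j}\rho_{l}\tilde M_{l}^{1/2}.
\end{equation}

We apply \eqref{boot} twice. The first time we obtain $\tilde x^{l}$ by recording $[x_{t}]_{l}$ at equally spaced points of the $n$th grid and keeping it constant in between. In view of the H\"older continuity of $x$, a spacing of order $\max(\tau_{n},\rho_{l}^{1/\alpha})$ is admissible. Then $\tilde M_{l}\leq Cl\min(2^{l/\alpha},8^{n})$. Splitting the sum in \eqref{boot} at $l=3n$ we see that it is at most $Cn^{3/2}2^{\gamma n/4}\leq C2^{j/2}$. Hence $\bar R_{j}\leq C2^{3j/2}$ for all $j$.

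The second time we take $\tilde x^{l}_{t}=y^{l}_{\kappa_{l\wedge n}(t)}$. Now $\tilde M_{l}=M_{l}\leq Cl2^{3l/2}$, the sum is bounded, and $\bar R_{j}\leq C2^{j}$.

The process $L^{j}$ consists of $R_{j}$ jumps of size at most $4\rho_{j}$ and of the integral of $\beta_{j}(t,y^{j}_{t})-b(t,x_{t})$. This yields the bound for its variation. Finally, $|L^{j}_{t}|\leq|J_{t}|+K2^{-\gamma n}+80\rho_{j}$. We use \eqref{chain} with the second choice of $\tilde x^{l}$ and with $\theta$ equal to a basis vector times $I_{[s,t)}$, and let $n\to\infty$. This shows that $E|L^{j}_{t}|\leq N\sum_{l\geq j}\rho_{l}\sqrt{M_{l}}\to0$. \qed

Until the proof of Theorem \ref{key} we fix $j\geq k$ and write
$$
\rho=\rho_{j},\quad y=y^{j},\quad z=y-x,\quad U_{t}=(x_{t},z_{t}),\quad
\cA_{m}=\sum_{l\geq m}2^{m-l}\sqrt{M_{l}} .
$$
By Lemma \ref{rough}, $\cA_{m}\leq C\sqrt m\,2^{m/2}$. For bounded $\bR^{d}$-valued functions $\psi_{t}(x,z)$ set
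$$
\Pi(\psi)=E\int\psi_{t}(U_{t})\cdot\big(\beta_{j}(t,y_{t})-b(t,x_{t})\big)\,dt .
$$
The following inequality is our substitute for It\^o's formula.

\begin{lemma}\label{ito}
Let $m,n\geq j$ and let $t_{i}$ be the points of the $n$th grid in $[s,T]$. Let $f_{t}(x,z)=f^{i}(x,z)$ for $t\in[t_{i},t_{i+1})$, where the $f^{i}$ are nonrandom and have bounded continuous derivatives of orders $1,2,3$. Suppose that for a process $\Phi_{t}$, all $z$, and all $x$ with $|x-x_{t}|\leq40\rho_{m}$,
\begin{equation}\label{fbounds}
\begin{gathered}
|D_{x}f_{t}|+\rho_{m}|D^{2}_{x}f_{t}|+\rho|D_{x}D_{z}f_{t}|\leq\Phi_{t}\leq N/\rho_{m},\\
\rho|D_{z}f_{t}|+\rho^{2}|D^{2}_{z}f_{t}|\leq N .
\end{gathered}
\end{equation}
Then
\begin{multline*}
\sum_{i}E\big[f^{i}(U_{t_{i+1}-})-f^{i}(U_{t_{i}})\big]\leq\frac12E\int\operatorname{tr}\big(a(t,x_{t})D^{2}_{x}f_{t}(U_{t})\big)\,dt\\
+\Pi(D_{z}f)+N(\|\Phi\|+\sqrt\varepsilon)(\cA_{m}+\sqrt{M_{j}}).
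\end{multline*}
\end{lemma}

Proof. For $l\geq m$ put $U^{l}=(y^{l},y-y^{l})$ and
$$
H^{l}_{t}=D_{x}f_{t}(U^{l}_{t})\hat\sigma^{l}_{t}+D_{z}f_{t}(U^{l}_{t})(\hat\sigma^{j}_{t}-\hat\sigma^{l}_{t}).
$$
By \eqref{close},
$$
|U^{l+1}-U^{l}|\leq N\rho_{l},\quad|\hat\sigma^{l+1}-\hat\sigma^{l}|\leq N\rho_{l}G_{t},\quad|\hat\sigma^{j}-\hat\sigma^{l}|\leq N\min(1,\rho G_{t}).
$$
Together with \eqref{fbounds} this gives
$$
|H^{m}_{t}|\leq N(\Phi_{t}+G_{t}),\quad|H^{l+1}_{t}-H^{l}_{t}|\leq N2^{m-l}(\Phi_{t}+G_{t}).
$$
The last difference has complexity $M_{j}+M_{l}+M_{l+1}$. By Lemma \ref{gibbs} the integrals $\int H^{l}dw$ converge in the mean to a random variable $\mathcal M$ with
$$
E|\mathcal M|\leq N(\|\Phi\|+\sqrt\varepsilon)(\cA_{m}+\sqrt{M_{j}}).
$$

For fixed values of $\xi_{j}$ and $\xi_{l}$ the process $U^{l}$ is a semimartingale on $\Omega$. We apply It\^o's formula to $f^{i}(U^{l})$ on $[t_{i},t_{i+1})$, where $y$ has no jumps, and then substitute the actual $\xi_{j},\xi_{l}$. The second order remainders of the jumps sum up to at most a constant, independent of $l$, times $\rho_{l}^{2}R_{l}$. By Lemma \ref{rough} this tends to zero in the mean.

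The formula also contains the integral of $(D_{x}f^{i}-D_{z}f^{i})(U^{l}_{t-})$ with respect to $L^{l}$. As $l\to\infty$, the integrand converges uniformly to a continuous function, which can be uniformly approximated by step functions with dyadic steps. By Lemma \ref{rough} this integral tends to zero in probability.

In the other terms we use that $\hat\sigma^{l}_{t}\to S_{t}:=\sigma(t,x_{t})$ boundedly, for almost all $t$. With $Q_{t}=\hat\sigma^{j}_{t}-S_{t}$ we find that, (a.s.), $\sum_{i}[f^{i}(U_{t_{i+1}-})-f^{i}(U_{t_{i}})]$ equals $\mathcal M$ plus the time integral of
$$
\tfrac12\operatorname{tr}(aD_{x}^{2}f)+\operatorname{tr}(S^{*}D_{x}D_{z}f\,Q)+\tfrac12\operatorname{tr}(QQ^{*}D^{2}_{z}f)+b\cdot D_{x}f+(\beta_{j}-b)\cdot D_{z}f .
$$
Since $|Q_{t}|\leq N\rho G_{t}$, the three middle terms are bounded by $N(G_{t}+|b|)\Phi_{t}+NG_{t}^{2}$. Taking expectations finishes the proof. \qed

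\section{Fisher information and the number of restarts}\label{fisher}

The quantity $\Pi(\psi)$ turns out to be small when the conditional distribution of $z_{t}$ given $x_{t}=x$ varies slowly with $x$. To measure this we replace $z_{t}$ with a random label that remembers a little of each Fourier mode.

For $\lambda\in\bZ^{d}$ put $e_{\lambda}(z)=\exp(i\lambda\cdot z/(20\rho))$. A cube of periods of these functions contains $B_{60\rho}$, whereas $|z_{t}|\leq40\rho$. For $\ell=(\lambda,\iota)\in\bZ^{d}\times\{0,1,2,3\}$ let $c_{\ell}$ be proportional to $(1+|\lambda|)^{-2d-4}$, with $\sum c_{\ell}=1$, and let
$$
\chi_{\ell}(z)=c_{\ell}\Big(1+\frac12\cos\Big(\frac{\lambda\cdot z}{20\rho}+\frac{\iota\pi}{2}\Big)\Big).
$$
Then $\sum\chi_{\ell}=1$. For $m\geq j$ introduce
$$
q^{m}_{t}(x,\ell)=E\eta_{\rho_{m}}(x-x_{t})\chi_{\ell}(z_{t}),\quad p^{m}_{t}=\sum_{\ell}q^{m}_{t},\quad h^{m}_{t}=\frac{q^{m}_{t}}{c_{\ell}p^{m}_{t}}\in\Big[\frac12,\frac32\Big],
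$$
$$
F_{m}(t)=\sum_{\ell}\int_{\bR^{d}}\frac{|Dq^{m}_{t}|^{2}}{q^{m}_{t}}\,dx,\qquad\Gamma_{t}=\sum_{m\geq j}2^{j-m}\sqrt{F_{m}(t)} .
$$
Also let $F_{m}=\int F_{m}(t)\,dt$ and $\Gamma^{2}=\int\Gamma_{t}^{2}\,dt$. Since $|D\ln q^{m}_{t}|\leq N/\rho_{m}$, the $F_{m}$ are finite.

Fix $t$ with $\Gamma_{t}<\infty$ and drop it from the notation for densities. Let $\operatorname{dist}(q,q')$ be the $L_{2}$-distance in $(x,\ell)$ between $\sqrt q$ and $\sqrt{q'}$. Clearly,
$$
\operatorname{dist}(q^{m}(\cdot+v),q^{m})\leq|v|\sqrt{F_{m}(t)} .
$$
The function $\operatorname{dist}^{2}$ is convex, and $q^{m}*\eta_{\rho_{m+1}}=q^{m+1}*\eta_{\rho_{m}}$. Comparing this common function with $q^{m}$ and with $q^{m+1}$ we get
$$
\operatorname{dist}(q^{m},q^{m+1})\leq N\rho_{m}\big(\sqrt{F_{m}(t)}+\sqrt{F_{m+1}(t)}\big).
$$
Thus $q^{m}$ converges in $L_{1}$ to a function $q^{\infty}$, which has to be the density of the measure $E\chi_{\ell}(z_{t})I_{x_{t}\in dx}$. Define $p^{\infty}$ and $h^{\infty}$ as above, with $h^{\infty}=1$ where $p^{\infty}=0$. For $j\leq m\leq\infty$ we have
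\begin{equation}\label{hell}
\operatorname{dist}(q^{m}(\cdot+v),q^{j})+\operatorname{dist}(q^{m}(\cdot+v),q^{m})\leq N(\rho+|v|)\Gamma_{t}.
\end{equation}

For each $x$ the vector $(c_{\ell}h^{m}(x,\ell))^{1/2}$ has length one and is obtained by normalizing the vector $(q^{m}(x,\ell))^{1/2}$ of length $p^{m}(x)^{1/2}$. By the triangle inequality, $p^{m}(x)^{1/2}$ times the distance between these unit vectors at $x$ and $x+v$ is at most twice the distance between the original vectors. Therefore \eqref{hell} implies that
\begin{equation}\label{cond}
\int_{\bR^{d}}p^{m}(x)|h^{m}(x+v,\ell)-h^{m}(x,\ell)|^{2}\,dx\leq Nc_{\ell}^{-1}(\rho+|v|)^{2}\Gamma_{t}^{2}.
\end{equation}

Let $V$ be an independent variable with density $\eta_{\rho}$. For a Borel function $u$ on $\bR^{d}$ write
$$
\langle u\rangle_{t}^{2}=E|u(x_{t}+V)-u(x_{t})|^{2}.
$$

\begin{lemma}\label{flux}
Suppose that $\Gamma_{t}<\infty$, $|u|\leq1$, and
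\begin{equation}\label{slow}
\langle u\rangle_{t}\leq N\rho\Gamma_{t}(1+|\lambda|)^{d+2}.
\end{equation}
Then
$$
\big|Eu(x_{t})e_{\lambda}(z_{t})\big(\beta_{j}(t,y_{t})-b(t,x_{t})\big)\big|\leq N\rho(\fre_{t}^{2}+\fre_{t}\Gamma_{t})(1+|\lambda|)^{d+2}.
$$
\end{lemma}

Proof. Replacing $b$ with $b_{j}$ produces an error of at most $\rho\fre_{t}^{2}$. We omit the argument $t$ of the coefficients and put $X=x_{t}+V$ and $\omega(v,z)=\eta_{\rho}(v-z)/\eta_{\rho}(v)$. Averaging over $V$ turns $\omega(V,z_{t})$ into $1$ and $\omega(V,z_{t})\bar b_{j}(X)$ into $\beta_{j}(y_{t})$.

On $B_{60\rho}$ the derivatives of $\omega$ with respect to $z/\rho$ are bounded uniformly in $v$. Using a cut-off function we obtain, for $|z|\leq40\rho$,
$$
\omega(v,z)=\sum_{\mu\in\bZ^{d}}\omega_{\mu}(v)e_{\mu}(z),\qquad|\omega_{\mu}|\leq N(1+|\mu|)^{-2d-4}.
$$

Let $\bar e_{\lambda}(x_{t})$ be the conditional expectation of $e_{\lambda}(z_{t})$ given $x_{t}$. The real and imaginary parts of $\bar e_{\lambda}$ are $2h^{\infty}(\cdot,\ell)-2$ with $\ell=(\lambda,0)$ and $\ell=(\lambda,3)$. By \eqref{cond}, $\bar e_{\lambda}$ satisfies \eqref{slow}. Hence $W_{\mu}:=u\bar e_{\lambda+\mu}$ is bounded by $2$, and
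$$
\langle W_{\mu}\rangle_{t}\leq N\rho\Gamma_{t}(1+|\lambda|)^{d+2}(1+|\mu|)^{d+2}.
$$

After conditioning on $(x_{t},V)$, the expectation we are estimating becomes the sum over $\mu$ of
$$
EW_{\mu}(x_{t})\omega_{\mu}(V)\big(\bar b_{j}(X)-b_{j}(x_{t})\big).
$$
Put $\bar\omega_{\mu}=E\omega_{\mu}(V)$. Since $EW_{\mu}(X)\bar b_{j}(X)=EW_{\mu}(X)b_{j}(x_{t})$, this term equals
\begin{multline*}
E\big(W_{\mu}(x_{t})-W_{\mu}(X)\big)\big(\omega_{\mu}(V)\bar b_{j}(X)-\bar\omega_{\mu}b_{j}(x_{t})\big)\\
+EW_{\mu}(X)\bar b_{j}(X)\big(\omega_{\mu}(V)-\bar\omega_{\mu}\big).
\end{multline*}
The first expectation is at most $2\fre_{t}\langle W_{\mu}\rangle_{t}\sup|\omega_{\mu}|$ in absolute value. As $\omega_{\mu}-\bar\omega_{\mu}$ has zero mean, the second one is
$$
\iint W_{\mu}(x)\bar b_{j}(x)\big(\omega_{\mu}(v)-\bar\omega_{\mu}\big)\eta_{\rho}(v)\big(p^{\infty}(x-v)-p^{j}(x)\big)\,dv\,dx .
$$
We write the difference of the densities as the difference of their square roots times the sum, and use the Cauchy--Schwarz inequality. Observe that
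$$
\iint|\bar b_{j}(x)|^{2}\eta_{\rho}(v)\big(p^{\infty}(x-v)+p^{j}(x)\big)\,dv\,dx=2E|\bar b_{j}(X)|^{2}\leq2\fre_{t}^{2}.
$$
By \eqref{hell} the second expectation is therefore at most $N\rho\Gamma_{t}\fre_{t}\sup|\omega_{\mu}|$ in absolute value. The resulting series in $\mu$ converges and gives the required bound. \qed

Introduce
$$
\cB_{j}=\sum_{m\geq j}2^{j-m}\cA_{m}=\sum_{l\geq j}(l-j+1)2^{j-l}\sqrt{M_{l}} .
$$

\begin{lemma}\label{entropy}
We have $\Gamma\leq N\cB_{j}$.
\end{lemma}

Proof. Fix $m\geq j$, write $q_{t}=q^{m}_{t}$, and set
$$
f_{t}(x,z)=\sum_{\ell}\chi_{\ell}(z)\big(\eta_{\rho_{m}}*\ln(q_{t}(\cdot,\ell)/c_{\ell})\big)(x).
$$
Equivalently,
\begin{equation}\label{split}
f_{t}=\eta_{\rho_{m}}*\ln p^{m}_{t}+\sum_{\ell}\chi_{\ell}(z)u_{\ell,t}(x),\qquad u_{\ell,t}=\eta_{\rho_{m}}*\ln h^{m}_{t}(\cdot,\ell),
\end{equation}
where $|u_{\ell,t}|\leq1$. The properties of $\eta$ and the convergence of $\sum c_{\ell}|\lambda|^{3}$ show that $f_{t}$ is as smooth as Lemma \ref{ito} requires. They also show that \eqref{fbounds} holds with
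$$
\Phi_{t}^{2}=N\sum_{\ell}c_{\ell}\big(\eta_{\rho_{m}}*|D\ln q_{t}(\cdot,\ell)|^{2}\big)(x_{t}).
$$
Since $c_{\ell}p^{m}_{t}\leq2q_{t}$, we have $\|\Phi\|^{2}\leq NF_{m}$.

Consider the entropy
$$
\mathcal H(t)=Ef_{t}(U_{t})=\sum_{\ell}\int_{\bR^{d}}q_{t}\ln(q_{t}/c_{\ell})\,dx .
$$
The bound $q_{t}\leq Nc_{\ell}\rho_{m}^{-d}$ gives $\mathcal H\leq Nm$. By Jensen's inequality $\mathcal H(t)$ can only decrease if we replace $q_{t}$ under the logarithm with another probability density. Taking $c_{\ell}\eta_{2^{k}}$ and recalling that $|x_{t}|\leq2^{k}$, we get $\mathcal H\geq-Nk$. Taking $q_{t'}$, we get $Ef_{t'}(U_{t})\leq\mathcal H(t)$. The same is true for the left limits.

Hence, for the points $t_{i}$ of the $n$th grid, $n\geq j$, and $f^{i}=f_{t_{i+1}-}$,
$$
\mathcal H(t_{i+1}-)-\mathcal H(t_{i})\leq E\big[f^{i}(U_{t_{i+1}-})-f^{i}(U_{t_{i}})\big].
$$
Similarly, $\mathcal H(t)-\mathcal H(t-)\leq E[f_{t}(U_{t})-f_{t}(U_{t-})]$. By \eqref{split} this is at most twice the probability of a restart at $t$. We sum these inequalities, apply Lemma \ref{ito}, and let $n\to\infty$. Off the $j$th grid, $\Phi_{t}$ and the derivatives of $f_{t}$ are continuous in $t$, and they are bounded. So by dominated convergence
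\begin{multline}\label{balance}
-\frac12E\int\operatorname{tr}\big(a(t,x_{t})D_{x}^{2}f_{t}(U_{t})\big)\,dt\leq Nm+2\bar R_{j}+\Pi(D_{z}f)\\
+N(\sqrt{F_{m}}+1)(\cA_{m}+\sqrt{M_{j}}).
\end{multline}

Next, since $\eta$ is even, $-E\operatorname{tr}(a(t,x_{t})D_{x}^{2}f_{t}(U_{t}))$ equals
$$
\sum_{\ell}\int_{\bR^{d}}D\ln q_{t}(x,\ell)\cdot E\big[\chi_{\ell}(z_{t})a(t,x_{t})D\eta_{\rho_{m}}(x-x_{t})\big]\,dx .
$$
If we replace $a(t,x_{t})$ here with $a_{m}(t,x):=(a*\zeta_{\rho_{m}})(t,x)\in\bS_{\delta}$, the expectation becomes $a_{m}Dq_{t}$, and the whole expression is at least $\delta F_{m}(t)$. Let $V'$ be an independent variable with density $\eta_{\rho_{m}}$. By the Cauchy--Schwarz inequality the error of the replacement is at most
$$
N\rho_{m}^{-1}\sqrt{F_{m}(t)}\,\big(E|a(t,x_{t})-a_{m}(t,x_{t}+V')|^{2}\big)^{1/2}\leq N\fre_{t}\sqrt{F_{m}(t)},
$$
where we used \eqref{osc} with $K=1+|V'|/\rho_{m}$. As $m\leq\cA_{m}^{2}$ and $\bar R_{j}\leq M_{j}$, \eqref{balance} now yields
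\begin{equation}\label{Fm}
F_{m}\leq N\big(\cA_{m}^{2}+M_{j}+|\Pi(D_{z}f)|\big).
\end{equation}

By \eqref{beta} we have the trivial bound $|\Pi(D_{z}f)|\leq N/\rho$. With it, \eqref{Fm} and the estimate $\cA_{m}\leq C\sqrt m\,2^{m/2}$ show that
$$
\Gamma\leq\sum_{m\geq j}2^{j-m}\sqrt{F_{m}}<\infty .
$$

To improve on the trivial bound, note that $x_{t}+V'$ has density $p^{m}_{t}$ and that $\ln$ is Lipschitz on $[1/2,3/2]$. By Jensen's inequality and \eqref{cond}, $u_{\ell,t}$ satisfies \eqref{slow} for $\ell=(\lambda,\iota)$. Furthermore, $D_{z}f=\sum u_{\ell,t}D\chi_{\ell}$, and $D\chi_{\ell}$ is a combination of $e_{\pm\lambda}$ with coefficients bounded by $N\rho^{-1}(1+|\lambda|)^{-2d-3}$. Since $\sum(1+|\lambda|)^{-d-1}<\infty$, Lemma \ref{flux} gives
$$
|\Pi(D_{z}f)|\leq N(\varepsilon+\sqrt\varepsilon\,\Gamma)\leq N(1+\Gamma).
$$
Coming back to \eqref{Fm} and summing over $m$ we obtain $\Gamma\leq N\cB_{j}+N\sqrt{1+\Gamma}$. As $\Gamma<\infty$ and $\cB_{j}\geq1$, the assertion follows. \qed

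\begin{lemma}\label{count}
For all $j\geq k$ we have $\bar R_{j}\leq10^{-3}+N\sqrt\varepsilon\,\cB_{j}$.
\end{lemma}

Proof. The variable $o^{j}$ takes either one value or two values at a distance between $14\rho$ and $34\rho$. Hence there is a smooth function $\varphi(z)$, with the same periods as the $e_{\lambda}$, which equals $|z-o|^{2}/\rho^{2}$ on $B_{3\rho}(o)$ for each value $o$ of $o^{j}$. We can choose it so that its derivatives with respect to $z/\rho$, up to order $2d+5$, are bounded by $N$. Then the Fourier coefficients of $\rho D\varphi$ are at most $N(1+|\lambda|)^{-2d-4}$. By Lemma \ref{flux} with $u=1$ and Lemma \ref{entropy},
$$
|\Pi(D\varphi)|\leq N(\varepsilon+\sqrt\varepsilon\,\Gamma)\leq N\sqrt\varepsilon\,\cB_{j}.
$$
By \eqref{close}, $\varphi(z_{t})=|z_{t}-o^{j}|^{2}/\rho^{2}$. This process is nonnegative, starts below $10^{-4}$, and drops by more than $1/2$ at each restart. Lemma \ref{ito} with $f=\varphi$, $\Phi=0$, and $m=n=j$ gives
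$$
\bar R_{j}/2\leq10^{-4}+\Pi(D\varphi)+N\sqrt\varepsilon\,(\cA_{j}+\sqrt{M_{j}}),
$$
and the lemma follows. \qed

{\bf Proof of Theorem \ref{key}}. By Lemma \ref{rough},
$$
Y:=\sup_{h\geq0}2^{-h}(1+\bar R_{k+h})<\infty .
$$
By \eqref{Mj}, $M_{k+h}\leq Nk(1+h)2^{h}Y$. Since $\varepsilon k=\varepsilon_{0}$, Lemma \ref{count} shows that
\begin{align*}
\bar R_{k+h}&\leq10^{-3}+N\sqrt{\varepsilon_{0}Y}\,2^{h/2}\sum_{i\geq0}(i+1)2^{-i/2}\sqrt{1+h+i}\\
&\leq10^{-3}+N\sqrt{\varepsilon_{0}Y}\,2^{h}.
\end{align*}
Thus $Y\leq2+N\sqrt Y$, so that $Y\leq N$. Taking $h=0$ we get $\bar R_{k}\leq10^{-3}+N\sqrt{\varepsilon_{0}}$. We choose $\varepsilon_{0}$ so that $\bar R_{k}<1/2$.

Then there is $w\in A$ for which $R_{k}=0$ for both outcomes of the coin. For this $w$ the function $y^{k}$ is the same for both outcomes, because it starts at $g'$ and solves the same equation. As there is no restart at $T$,
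$$
|y^{k}_{T}-x'_{T}|\leq\rho_{k},\qquad|y^{k}_{T}-x''_{T}-(g'-g'')|\leq\rho_{k}.
$$
So $x''_{T}-x'_{T}$ is within $2\rho_{k}$ of $g''-g'$, while $x''_{s}-x'_{s}$ is within $\rho_{k}/100$ of it. This contradicts \eqref{apart}. \qed

\section{Strong solutions and examples}\label{applications}

{\bf Proof of Theorem \ref{strong}}. Obviously (c) implies (a), and by Lemma \ref{adapted} (a) implies (b). Assume (b). The pairs $(w,x)$ such that $x$ is a path solution of finite energy starting at $x_{0}$ form a Borel set. By Theorem \ref{main} almost all its sections consist of one point. Hence the solution is a measurable function $\Psi(w)$.

Fix $t$. Let $\tilde w$ coincide with $w$ on $[0,t]$ and be continued by an independent Wiener process. Almost surely the fields $\Sigma^{n}$ computed for $w$ and for $\tilde w$ agree on $[0,t]$. Therefore the restriction of $\Psi(\tilde w)$ to $[0,t]$ is a path solution for $w$. By Theorem \ref{main}, $\Psi_{t}(\tilde w)=\Psi_{t}(w)$ (a.s.). This means that $\Psi$ is adapted to the completed filtration of $w$. By Lemma \ref{adapted} it satisfies \eqref{eq} in It\^o's sense, which proves (c). The last assertion follows from Theorem \ref{main} and Lemma \ref{adapted}. \qed

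\begin{example}
Suppose that $|b(t,\cdot)|$ and the Lipschitz constant of $\sigma(t,\cdot)$ are bounded by a square integrable function of $t$. These are the ``bounded parts'' in \cite{Kr_23}. Then every path solution has finite energy. Thus, for almost every $w$, there is at most one path solution through each point $(t,x)$, with no condition on the solution. For each fixed $x_{0}$, condition (a) of Theorem \ref{strong} holds by It\^o's and Girsanov's theorems. This extends the theorem of \cite{Da_07} to diffusion coefficients that are only Lipschitz in $x$ and measurable in $t$.
\end{example}

For the other two examples we use the superposition principle (Theorem 2.5 of \cite{Tr_16}). Let $p_{t}$ be a weakly continuous family of probability densities which satisfies, in the sense of distributions,
\begin{equation}\label{FP}
\partial_{t}p=\tfrac12D_{ik}(a^{ik}p)-D_{i}(b^{i}p),
\end{equation}
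and for which $|b|p$ is summable. The principle says that the martingale problem for $(a,b)$ then has a solution with marginal densities $p_{t}$. Suppose in addition that $p_{0}>0$ and
\begin{equation}\label{FPenergy}
\int_{0}^{1}\int_{\bR^{d}}(|b|^{2}+G^{2})p\,dx\,dt<\infty .
\end{equation}
Conditioning on the starting point, we see that (a) of Theorem \ref{strong} holds for almost all $x_{0}$. For these $x_{0}$ there is a strong solution, and (a.s.) it is the only path solution of finite energy.

In both examples we take a Gaussian $p_{0}$, mollify $a$ and $b$ in $(t,x)$, and obtain $p$ as a weak limit of the corresponding solutions of \eqref{FP}. The bounds given below are uniform in the mollification. They control the mean of $\int|b|^{2}dt$ for the approximating processes, which gives tightness. They also allow us to pass to the limit in \eqref{FP}.

\begin{example}
Let $b,D\sigma\in L_{2}([0,1]\times\bR^{d})$, with norms of any size, and let $\frac12D_{ik}a^{ik}=D_{i}b^{i}$. The last identity survives mollification and means that constants satisfy \eqref{FP}. By the maximum principle $p\leq\sup p_{0}$. By the Hardy--Littlewood theorem $G\in L_{2}$, and \eqref{FPenergy} follows.
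\end{example}

\begin{example}
Let $d\geq3$ and $q\in(2,d]$. As in the conjecture of \cite{Kr_23}, assume that
$$
f:=|b|+|D\sigma|\leq f_{M}+\bar f(t),
$$
where $\bar f\in L_{2}(0,1)$ and, for each $t$, the mean of $f_{M}^{q}(t,\cdot)$ over any ball of radius $\rho\leq1$ is at most $(\hat f/\rho)^{q}$. In this example the constants $N$ also depend on $q$. The Chiarenza--Frasca inequality \cite{CF_90}, in the local form used in Section 5 of \cite{Kr_23}, says that
$$
\int_{\bR^{d}}f_{M}^{2}u^{2}\,dx\leq N\hat f^{2}\int_{\bR^{d}}(|Du|^{2}+u^{2})\,dx .
$$
Put $m=q/(q-2)$ and $u=(p/\eta)^{m/2}$. For the mollified coefficients, write \eqref{FP} in divergence form, multiply it by $\eta^{-m}p^{m-1}$, and integrate by parts. With $f$ also mollified, we get
$$
\frac{d}{dt}\int_{\bR^{d}}u^{2}\,dx\leq-\frac1N\int_{\bR^{d}}|Du|^{2}\,dx+N\int_{\bR^{d}}(1+f^{2})u^{2}\,dx .
$$
If $\hat f$ is small enough in terms of $d,d_{1},\delta,q$, Gronwall's inequality bounds $p_{t}/\eta$ in $L_{m}$ uniformly in $t$. The $L_{q}$-norms of $|b|+G$ over unit balls are at most $N(1+\bar f(t))$. Since $m$ is conjugate to $q/2$, H\"older's inequality gives \eqref{FPenergy}.

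Thus, for the Morrey coefficients of \cite{Kr_23} and almost every starting point, there is a strong solution which is unique path by path among all solutions of finite energy.
\end{example}

\end{document}
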